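\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\XX}{\mathbb X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\der}{\mathrm{der}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
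\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GK}{GK}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}

\title[Differential operators on horospherical varieties]{Differential operators on Braverman-Kazhdan spaces and horospherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every parabolic subgroup $P$ of every split reductive group $G$ in characteristic zero, we prove that the ring of differential operators on $P^{\der}\backslash G$ is a simple Noetherian domain, quantizes the ring of functions on the cotangent bundle, and satisfies the Bernstein inequality. Up to isomorphism it depends only on the Levi subgroup of $P$. The first three assertions extend to all normal $\qq$-Gorenstein affine horospherical varieties. Without the $\qq$-Gorenstein hypothesis the ring is still a Noetherian quantization, but simplicity and the Bernstein inequality can fail.
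\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a field $K$ of characteristic zero. Given a normal affine $K$-variety $X$ with smooth locus $X^{\sm}$, we write $\cD(X)$ for Grothendieck's ring of differential operators on $K[X]$, and $\gr\cD(X)$ for the graded ring of its order filtration. The theory of $D$-modules on a smooth $X$ rests on three facts.
\begin{enumerate}
\item $\cD(X)$ is a Noetherian domain, and it is simple.
\item The symbol map $\gr\cD(X)\to K[T^*X^{\sm}]$ is bijective.
\item Nonzero finitely generated $\cD(X)$-modules have Gelfand-Kirillov dimension at least $\dim X$ (the Bernstein inequality).
\end{enumerate}
Singular varieties can behave very differently. On the cone over a smooth plane cubic, for example, $\cD(X)$ is neither Noetherian nor simple \cite{BGG}.

Let $P$ be a parabolic subgroup of a split connected reductive group $G$. The \textbf{Braverman-Kazhdan space} $X_P$ is the affine closure of $X_P^\circ:=P^{\der}\backslash G$. Over a local field, the $L^2$-spaces of $X_P^\circ$ and $X_Q^\circ$ are related by a Fourier transform whenever $P$ and $Q$ share a Levi subgroup \cite{BK}. For a Borel subgroup, Bezrukavnikov, Braverman and Positselskii \cite{BBP} used an algebraic form of these transforms to show that $\cD(X_P)$ is Noetherian. The rest of (1)--(3) in that case is due to Levasseur and Stafford \cite{LS} and to Ginzburg and Riche \cite{GR}. Quadric cones are treated in \cite{LSS,Sl}, and toric varieties in \cite{Mu}.

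The work closest to ours is that of Hsu \cite{Hsu26}, where $P$ is maximal and $G$ is almost simple, simply connected, and not of type $E$ or $F$. There the real harmonic analysis of \cite{Hsu21} supplies a subalgebra $W_{X_P}\subseteq\cD(X_P)$, and (1)--(3) are obtained by identifying the two rings. For general $P$ there are results on the commutative side. Fu and Liu \cite{FL} proved that $K[T^*X_P^\circ]$ is finitely generated and has symplectic singularities, and likewise for every quasi-affine horospherical homogeneous space. For $G=\mathrm{SL}_n$, Grantcharov and Slipper \cite{GS} constructed isomorphisms $K[T^*X_P^\circ]\cong K[T^*X_Q^\circ]$ over $K=\mathbb C$, which they expected to admit a quantization.

We prove (1)--(3) for $X_P$ with no restriction on $G$ or $P$. We also construct Fourier isomorphisms
\[
\cF_{P|Q}:\cD(X_P)\xrightarrow{\ \sim\ }\cD(X_Q),\qquad \cF_{Q|Q'}\circ\cF_{P|Q}=\cF_{P|Q'},
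\]
for all parabolic subgroups with a common Levi subgroup (Theorem \ref{thm:Fourier}). The method applies to an arbitrary normal affine horospherical variety $X$, and gives the following.
\begin{itemize}
\item The ring $\cD(X)$ is always a finitely generated Noetherian domain, and (2) always holds (Theorem \ref{thm:gr}).
\item If $X$ is a Braverman-Kazhdan space, or if $X$ is $\qq$-Gorenstein, then all of (1)--(3) hold (Theorems \ref{thm:simple} and \ref{thm:Bernstein}).
\item There is such an $X$, of dimension five and not $\qq$-Gorenstein, for which $\cD(X)$ is not simple and (3) is false (Example \ref{ex:counter}).
\end{itemize}
No result of \cite{Hsu21,Hsu26} is used in the proofs. This matters even for maximal $P$, because the identification $W_{X_P}=\cD(X_P)$ fails for the Siegel parabolic of $\mathrm{Sp}_4$ (Example \ref{ex:Sp4}). Theorem \ref{thm:generators} is a corrected form of it, valid for all $P$.

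The argument runs as follows. In \S\ref{sec:prelim} we attach to $X$ several rings of twisted differential operators, indexed by parabolic subgroups, and study their symbols. In \S\ref{sec:Fourier} we deduce from Bott's theorem that the weight spaces of these rings agree once polynomials in the Euler operators are inverted. A form of Gauss's lemma then removes the denominators and produces ring isomorphisms. For a single weight space, this is an analogue of the theorem of Braden, Proudfoot and Webster that universal translation bimodules do not depend on the symplectic resolution \cite[Proposition 6.24]{BPW}.

In \S\ref{sec:basic} we use the Fourier isomorphisms to reduce (2) to dominant weights, a strategy taken from \cite{GR,Hsu26}. We then show that certain invariant operators generate the unit ideal. The corresponding step in \cite{BBP,Hsu26} uses explicit formulas, which we replace by an estimate coming from the Casimir operator. From there, simplicity and the theory of $D$-modules in \S\ref{sec:Dmod} follow by the localization arguments of \cite{BBP,LS}.

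The Poisson summation conjecture suggests studying $\cD(X)$ for all normal affine spherical varieties; see \cite[\S1]{Hsu26}. Example \ref{ex:counter} shows that (1) and (3) cannot be expected in that generality. We do not know whether they hold for $\qq$-Gorenstein spherical varieties that are not horospherical.

\section{Preliminaries}\label{sec:prelim}

Let $T$ be a split maximal torus of $G$. Character groups are denoted by $\XX(\cdot)$ and Lie algebras by gothic letters. We identify $\fg$ with its dual by an invariant form $(\cdot,\cdot)$ that is rational and positive definite on $\XX(T)\otimes\qq$. Let $V(\mu)$ be the irreducible representation of $G$ with extremal weight $\mu$, so that $V(\mu)^*\cong V(-\mu)$. Geometric assertions are checked over an algebraic closure $\overline K$.

For a Levi subgroup $M\supseteq T$, let $\cP(M)$ be the set of parabolic subgroups with Levi factor $M$. Fix a positive system $\Phi_M^+$ for $M$, with half sum $\rho_M$. For $Q=MN_Q\in\cP(M)$, let $\Phi_Q$ be the set of roots in $\fg/\mathfrak q$, with half sum $\rho_Q$. We call $\mu\in\XX(M)\otimes\mathbb R$ \textbf{$Q$-dominant} if $(\mu,\alpha)\ge0$ for all $\alpha\in\Phi_Q$, and strictly so if these inequalities are strict. For $\mu\in\XX(M)$, let $\cO(\mu)$ be the line bundle on $\cB_Q:=Q\backslash G$ whose sections satisfy $f(qg)=\mu(q)f(g)$. If $\mu$ is $Q$-dominant, then $\cO(\mu)$ is globally generated and $H^0(\cB_Q,\cO(\mu))\cong V(\mu)$.

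A \textbf{big cell} is a $G(K)$-translate of the open Bruhat cell of $\cB_Q$. It is an affine space over which $G\to\cB_Q$ has a section. If $\nu$ is strictly $Q$-dominant, we call $f\in H^0(\cB_Q,\cO(\nu))$ \textbf{extremal} if it is a $G(K)$-translate of a highest weight vector. In that case $U_f:=\{f\ne0\}$ is a big cell.

\subsection{Horospherical varieties}

Let $\Gamma\subseteq\XX(T)$ be a finitely generated monoid contained in a closed Weyl chamber. Put $L:=\zz\Gamma$, and assume that $\Gamma=L\cap\qq_{\ge0}\Gamma$. Let $M$ be the Levi subgroup whose roots are those orthogonal to $L$, and let $P\in\cP(M)$ be the parabolic subgroup for which $\Gamma$ is dominant. From now on
\[
X:=\Spec\bigoplus_{\mu\in\Gamma}H^0(\cB_P,\cO(\mu)),\qquad n:=\dim X.
\]
Over $\overline K$ these are exactly the normal affine \textbf{horospherical} varieties, that is, those having a dense orbit whose stabilizer contains a maximal unipotent subgroup \cite{VP}.

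Let $\Xi\subset\Hom(L,\zz)$ be the set of primitive inward normals to those facets of $\qq_{\ge0}\Gamma$ which are not orthogonal to any $\alpha\in\Phi_P$. Thus $\Gamma$ consists of the $P$-dominant $\mu\in L$ with $\xi(\mu)\ge0$ for all $\xi\in\Xi$. A \textbf{chamber} is a connected component $C$ of the complement in $L\otimes\mathbb R$ of the hyperplanes defined by $\Phi_P$ and $\Xi$. The finitely generated monoids $L_C:=L\cap\overline C$ cover $L$. The points of $C$ are strictly dominant for a unique $Q(C)\in\cP(M)$. We call the groups $Q(C)$ \textbf{admissible}; $P$ is one of them.

Let $A$ be the split torus with $K[A]=\bigoplus_{\mu\in L}Ke^\mu$. For admissible $Q$, let $H_Q$ be the kernel of $Q\to A$, and put $Y_Q:=H_Q\backslash G$. This is an $A$-torsor over $\cB_Q$, whose restriction to a big cell $U$ is $U\times A$.

The space $X_P$ arises when $\Gamma$ consists of all $P$-dominant characters of $M$. In that case $L=\XX(M)$, the set $\Xi$ is empty, every $Q\in\cP(M)$ is admissible, and $Y_Q=X_Q^\circ$.

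For $\xi\in\Xi$, let $A_\xi:=\Spec K[e^\mu:\xi(\mu)\ge0]$, the product of an affine line and a torus. Let $X^\circ$ be the smooth variety obtained by gluing the spaces $A_\xi\times^AY_P$ along $Y_P$.

\begin{Lem}\label{lem:model}
The variety $X^\circ$ is an open subset of $X$ whose complement has codimension at least $2$. Hence $\cD(X)=\cD(X^\circ)$ and $K[T^*X^{\sm}]=K[T^*X^\circ]$.
\end{Lem}

\begin{proof}
A function $\varphi e^\mu$ with $0\ne\varphi\in K[U]$ is regular on $U\times A_\xi$ exactly when $\xi(\mu)\ge0$. So $K[X^\circ]=K[X]$. Take $\nu\in\Gamma$ in the interior of $\qq_{\ge0}\Gamma$, or in the relative interior of the facet of some $\xi\in\Xi$. Then $\nu$ is strictly $P$-dominant. The nonvanishing locus in $X^\circ$ of an extremal $f$ of weight $\nu$ is $U_f\times A$ or $U_f\times A_\xi$, respectively. These affine sets cover $X^\circ$, so $X^\circ\to X$ is an open immersion. Its complement contains no divisor, since $X$ is normal and affine and $K[X^\circ]=K[X]$.
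\end{proof}

\begin{Def}\label{def:balanced}
We say that $X$ is \textbf{balanced} if there is $\kappa\in L\otimes\qq$ such that $\kappa-\rho_P$ is orthogonal to every root of $G$, and $0<\xi(\kappa)<1$ for all $\xi\in\Xi$.
\end{Def}

\begin{Lem}\label{lem:balanced}
If $X$ is a Braverman-Kazhdan space or is $\qq$-Gorenstein, then $X$ is balanced.
\end{Lem}

\begin{proof}
For $X_P$ take $\kappa=\rho_P$. Suppose that $X$ is $\qq$-Gorenstein, so that the $L$-graded $K[X]$-module $H^0(X^\circ,\omega^{\otimes k})$ is invertible for some $k\ge1$. The components of $K[X]$ of weights $\mu\notin-\Gamma$ span a proper ideal, and every homogeneous element outside this ideal is a unit. So the module has a homogeneous generator, say of weight $\mu$. On $Y_P$, this generator is a nowhere vanishing section of $\cO(\mu)\otimes\omega_{\cB_P}^{\otimes k}=\cO(\mu-2k\rho_P)$. Hence $\mu-2k\rho_P$ is orthogonal to every root. Its order along the boundary divisor of $A_\xi\times^AY_P$ is $\xi(\mu)-k$, which must vanish. Take $\kappa=\mu/2k$.
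\end{proof}

Affine toric varieties ($G=T$) are also balanced: take a small $\kappa$ in the interior of $\qq_{\ge0}\Gamma$.

\subsection{Twisted differential operators}

Let $Q$ be admissible and put $\tau_Q:=\rho_P-\rho_Q$. This is the sum of the roots in $\Phi_P\setminus\Phi_Q$, so it is a character of $M$. Let $\cL_Q$ be the pullback of $\cO(\tau_Q)$ to $Y_Q$; its direct image on $\cB_Q$ is $\bigoplus_{\lambda\in L}\cO(\lambda+\tau_Q)$. Let
\[
\cD^Q=\bigoplus_{\mu\in L}\cD^Q_\mu
\]
be the ring of global differential operators on $\cL_Q$, graded so that $\cD^Q_\mu$ maps $\cO(\lambda+\tau_Q)$ to $\cO(\lambda+\mu+\tau_Q)$. We have $\cD^P=\cD(Y_P)$. If $X=X_P$, then every $\cL_Q$ is $G$-equivariantly trivial and $\cD^Q=\cD(X_Q)$.

Put $\fl:=L\otimes K=\fa^*$ and $S:=K[\fl]$, and let $F$ be the fraction field of $S$. We embed $S$ in $\cD^Q_0$ by letting $s$ act on $\cO(\lambda+\tau_Q)$ as the scalar $s(\lambda)$. Writing $s^\mu(\lambda):=s(\lambda+\mu)$, we have
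\begin{equation}\label{eq:shift}
sD=Ds^\mu\qquad(D\in\cD^Q_\mu).
\end{equation}
Together with the action of $\fg$, this gives a homomorphism from $\cU:=U(\fg)\otimes S$ to $\cD_0^Q$.

The space $\cD^Q_\mu$ consists of the global sections of a sheaf $\mathscr D_\mu$ on $\cB_Q$. Its sections over a big cell $U$ are $\cD(U)\otimes e^\mu S\subseteq\cD(U\times A)$. In particular $\cD^Q$ is a domain, and $\ord(DD')=\ord D+\ord D'$. Given $0\neq D\in\cD^Q_\mu\otimes_SF$, write $D=\sum D_j\otimes e^\mu s_j$ over $U$, with $s_j\in F$ and with the $D_j\in\cD(U)$ linearly independent over $K$. The \textbf{content} $c(D)\in F^\times/K^\times$ is the greatest common divisor of the $s_j$.

\begin{Lem}\label{lem:content}
The content does not depend on $U$, and $D\in\cD^Q_\mu$ if and only if $c(D)\in S$. If $D'\ne0$ has weight $\nu$, then $c(DD')=c(D)^\nu c(D')$.
\end{Lem}

\begin{proof}
For $0\ne s\in S$, the sheaf $\mathscr D_\mu/\mathscr D_\mu s$ is a locally free $\cO_{\cB_Q}$-module. So a global section that is divisible by $s$ over one big cell is divisible by $s$ over all of them, and the quotients glue. This proves the first two assertions. The third is Gauss's lemma, which applies because $\cD(U)\otimes S/(s)$ is a domain for irreducible $s$.
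\end{proof}

\subsection{Symbols}

View $\fl$ as a subspace of the center of $\mathfrak m$. Then $\mathfrak h_Q^\perp=\fl+\fn_Q$, so $T^*Y_Q$ is an $A$-torsor over $Z_Q:=(\fl+\fn_Q)\times^QG$. Taking symbols gives an inclusion
\[
\gr\cD^Q\subseteq R^Q:=K[T^*Y_Q]=\bigoplus_{\mu\in L}R^Q_\mu,\qquad R^Q_\mu=H^0(Z_Q,\cO(\mu)).
\]
The ring $\gr\cU=K[\fg\times\fl]$ acts through the projective morphism
\[
m_Q:Z_Q\longrightarrow\fg\times\fl,\qquad(z+y,g)\longmapsto(\Ad(g^{-1})(z+y),z).
\]
Let $\fl^{\reg}\subseteq\fl$ be the dense open set on which no root in $\Phi_P$ vanishes. An element $z\in\fl^{\reg}$ has centralizer $M$, and $N_Q$ acts simply transitively on $z+\fn_Q$. Hence
\begin{equation}\label{eq:reg}
Z_Q|_{\fl^{\reg}}\cong\fl^{\reg}\times M\backslash G,
\end{equation}
and $m_Q$ is a closed immersion over $\fg\times\fl^{\reg}$.

\begin{Lem}\label{lem:small}
There is a closed subset $\Sigma\subseteq\fg\times(\fl\setminus\fl^{\reg})$ such that, for every admissible $Q$, the map $m_Q$ is finite over the complement of $\Sigma$, and $m_Q^{-1}(\Sigma)$ has codimension at least $2$ in $Z_Q$.
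\end{Lem}

\begin{proof}
Let $E_Q\subset Z_Q$ be the closed set of points that are not isolated in their fiber. It lies over $\fl\setminus\fl^{\reg}$. For $z\in\fl$ with centralizer $G_z$, the group $Q\cap G_z$ is parabolic in $G_z$ with Levi factor $M$. By Richardson's theorem \cite{Ri}, some $y\in\fn_Q\cap\fg_z$ has a centralizer of dimension $\dim M$ in $G_z$. The $G$-orbit of $z+y$ then has dimension $2\dim\fn_Q$, which is the dimension of the irreducible variety $(z+\fn_Q)\times^QG$. So $E_Q$ meets this variety in a proper closed subset. It follows that $\dim E_Q\le\dim Z_Q-2$. Since $\dim Z_Q$ is independent of $Q$, the set $\Sigma:=\bigcup_Qm_Q(E_Q)$ has the required properties.
\end{proof}

\begin{Lem}\label{lem:coker}
The $\gr\cU$-module $R^Q_\mu$ is finitely generated. The quotient $R^Q_\mu/\gr\cD^Q_\mu$ is supported on $\Sigma$, and it vanishes if $\mu$ is $Q$-dominant.
\end{Lem}

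\begin{proof}
As $m_Q$ is projective, each $H^i:=H^i(Z_Q,\cO(\mu))$ is a finitely generated $\gr\cU$-module. By Lemma \ref{lem:small}, $H^1$ is supported on $\Sigma$.

The vector bundle $Z_Q\to\cB_Q$ is an extension of a trivial bundle by $T^*\cB_Q$, so its total space has trivial canonical bundle. Moreover $m_Q$ is birational onto its image. If $\mu$ is $Q$-dominant, then $\cO(\mu)$ is nef, and the relative Kawamata-Viehweg vanishing theorem \cite[Theorem 1-2-3]{KMM} gives $H^1=0$. (For $T^*\cB_Q$ this vanishing is due to Broer \cite{Br}.)

Right multiplication by $\cU$ makes the spectral sequence of the filtered sheaf $\mathscr D_\mu$ a spectral sequence of $\gr\cU$-modules, with $E_1^i=H^i$. In cohomological degree zero it is a descending chain $R^Q_\mu=E_1^0\supseteq E_2^0\supseteq\cdots$. The intersection of this chain is $\gr\cD^Q_\mu$, because the order filtration is bounded below. The differentials identify $E^0_j/E^0_{j+1}$ with $B_{j+1}/B_j$, where $0=B_1\subseteq B_2\subseteq\cdots$ are the modules of boundaries in $H^1$. This ascending chain stabilizes. Therefore $R^Q_\mu/\gr\cD^Q_\mu$ has a finite filtration whose quotients are subquotients of $H^1$.
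\end{proof}

In particular $\cD^Q_\mu$ is a finitely generated right $\cU$-module, and its order filtration is good. It also follows that $\cD^Q_0$ is a Noetherian domain, hence an Ore domain.

\section{Fourier isomorphisms}\label{sec:Fourier}

We begin by describing $\cD^Q$ up to $S$-torsion.

\begin{Lem}\label{lem:generic}
Let $Q$ be admissible and let $\mu\in L$.
\begin{enumerate}
\item We have $(\cD^Q_0)^G=S$.
\item Every nonzero $G$-stable right $\cU$-submodule $\cN\subseteq\cD^Q_\mu$ contains $\cD^Q_\mu s$ for some $0\neq s\in S$.
\item The torsion-free $S$-module $\Hom_G(V(\mu),\cD^Q_\mu)$ has rank one.
\item Let $\theta_\pm:V(\pm\mu)\to\cD^Q_{\pm\mu}$ be nonzero $G$-maps, and let $\{v_i\},\{v_i^*\}$ be dual bases of $V(\mu),V(-\mu)$. Then $\sum_i\theta_-(v_i^*)\theta_+(v_i)$ is a nonzero element of $S$, of degree $\ord\theta_-(v_1^*)+\ord\theta_+(v_1)$.
\item The skew field of fractions of $\cD_0^Q$ has center $F$.
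\end{enumerate}
\end{Lem}

\begin{proof}
We omit the superscript $Q$. Since $N_Q$ is transitive on $z+\fn_Q$ for regular $z$, we have $R_0^G=K[\fl+\fn_Q]^Q=S$. Assertion (1) follows by induction on the order.

Let $W$ be an irreducible $G$-module. By Lemma \ref{lem:coker} and Hilbert's finiteness theorem, $\Hom_G(W,R_\mu)$ is finitely generated over $R_0^G=S$. So for every $G$-stable right $\cU$-submodule $\cN\subseteq\cD_\mu$, the $S$-module $\Hom_G(W,\cD_\mu/\cN)$ has a good filtration. Its rank is therefore that of $\Hom_G(W,\gr\cD_\mu/\gr\cN)$. By Lemma \ref{lem:coker}, this is also the rank of $\Hom_G(W,R_\mu/\gr\cN)$.

Suppose $\cN\ne0$. Over $\fl^{\reg}$, the module $R_\mu$ is a line bundle on the closed subvariety \eqref{eq:reg} of $\fg\times\fl^{\reg}$. The support of $R_\mu/\gr\cN$ there is a proper closed $G$-stable subset, so it lies over a proper closed subset of $\fl^{\reg}$. Thus all the ranks above vanish, and $\cD_\mu/\cN$ is $S$-torsion. It is finitely generated over $\cU$ and $S$ is central in $\cU$, which proves (2).

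Now take $\cN=0$ and $W=V(\mu)$. The weight $\mu$ is dominant for some member of $\cP(M)$, so its weight space in $V(\mu)$ is an $M$-stable line. Let $v^*_{-\mu}\in V(\mu)^*$ be a nonzero vector of weight $-\mu$. By \eqref{eq:reg} and Frobenius reciprocity, the $G$-maps $V(\mu)\to R_\mu\otimes_SF$ are the maps
\begin{equation}\label{eq:symbol}
v\longmapsto\big((z,g)\mapsto a(z)\langle v^*_{-\mu},gv\rangle\big),\qquad a\in F.
\end{equation}
This proves (3). In (4), all nonzero elements in the image of $\theta_\pm$ have the same order, and their symbols are of the form \eqref{eq:symbol} with $a_\pm\ne0$. The sum of the products of these symbols is $a_-a_+\langle v^*_{-\mu},v_\mu\rangle\neq0$, where $v_\mu\in V(\mu)$ has weight $\mu$. Together with (1), this proves (4).

For (5), let $t$ be central. Then $\{u\in\cD_0:tu\in\cD_0\}$ is a nonzero two-sided ideal. It is stable under $\ad\fg$, hence under $G$, so it contains some $0\ne s\in S$ by (2). The element $ts\in\cD_0$ commutes with $\fg$, so it lies in $S$ by (1).
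\end{proof}

For $\mu=0$, the next proposition is a form of the fact that an induced ideal of $U(\fg)$ does not depend on the inducing parabolic; compare \cite{BJ}.

\begin{Prop}\label{prop:kernel}
Let $Q,Q'$ be admissible, and let $\theta:V(\mu)\to\cD^Q_\mu$ and $\theta':V(\mu)\to\cD^{Q'}_\mu$ be nonzero $G$-maps. For $v_j\in V(\mu)$ and $u_j\in\cU$, we have $\sum_j\theta(v_j)u_j=0$ if and only if $\sum_j\theta'(v_j)u_j=0$.
\end{Prop}

\begin{proof}
By symmetry we may assume that the first sum vanishes. Let $D'$ be the second sum, and let $k$ bound its order. Let $0\ne b\in S$ be an element given by Lemma \ref{lem:generic}(4) with $\theta_+=\theta$. Consider those $\lambda\in L$ for which $b(\lambda)\ne0$, both $\eta:=\lambda+\tau_{Q'}$ and $\eta+\mu$ are $Q'$-dominant, and the global sections of $\cO(\eta)$ generate its $k$-jets at every point of $\cB_{Q'}$. The last condition holds once $\cO(\eta)$ is the product of a globally generated line bundle and the $k$th power of a very ample one. Since $Q'$ is admissible, these $\lambda$ are Zariski dense in $\fl$.

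We have $\lambda+\tau_Q+\rho_Q+\rho_M=\eta+\rho_{Q'}+\rho_M$, and this weight is strictly dominant for $\Phi_M^+\cup\Phi_{Q'}$. With $i=|\Phi_Q\setminus\Phi_{Q'}|$, Bott's theorem \cite[II.5.5]{Ja} gives
\[
H^i(\cB_Q,\cO(\lambda+\tau_Q))\cong V(\eta)\cong H^0(\cB_{Q'},\cO(\lambda+\tau_{Q'})).
\]
These are isomorphisms of $\cU$-modules, with $S$ acting by evaluation at $\lambda$. The same holds with $\lambda+\mu$ in place of $\lambda$.

Differential operators act on sheaf cohomology, so $\theta$ and $\theta'$ each induce a $G$-map $V(\mu)\otimes V(\eta)\to V(\eta+\mu)$. The space of such maps has dimension at most the multiplicity of the weight $\mu$ in $V(\mu)$, which is one. The map induced by $\theta$ is nonzero, because $b(\lambda)\ne0$. So the map induced by $\theta'$ is a multiple of it, and $D'$ annihilates $H^0(\cB_{Q'},\cO(\eta))$. By the condition on jets, the specialization at $\lambda$ of $D'\in\cD(U)\otimes e^\mu S$ is zero. By density, $D'=0$.
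\end{proof}

\begin{Thm}\label{thm:Fourier}
For admissible $Q,Q'$ there is a $G$-equivariant isomorphism of $L$-graded algebras
\[
\cF_{Q|Q'}:\cD^Q\longrightarrow\cD^{Q'}
\]
that commutes with the homomorphisms from $\cU$. It is unique up to the action of $A(K)$. There is a homomorphism $\ell_{Q|Q'}:L\to\zz$ such that
\begin{equation}\label{eq:order}
\ord\cF_{Q|Q'}(D)=\ord D+\ell_{Q|Q'}(\mu)\qquad(0\ne D\in\cD^Q_\mu).
\end{equation}
These isomorphisms can be chosen so that $\cF_{Q'|Q''}\circ\cF_{Q|Q'}=\cF_{Q|Q''}$.
\end{Thm}

\begin{proof}
Write $\cD=\cD^Q$ and $\cD'=\cD^{Q'}$. For each $\mu$ choose nonzero $\theta,\theta'$ as in Proposition \ref{prop:kernel}, taking $\theta(1)=1$ and $\theta'(1)=1$ when $\mu=0$. By that proposition and Lemma \ref{lem:generic}(2), the rule $\theta(v)u\mapsto\theta'(v)u$ defines an isomorphism
\[
\phi_\mu:\cD_\mu\otimes_SF\longrightarrow\cD'_\mu\otimes_SF.
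\]
It is $G$-equivariant and right $\cU$-linear. It is left $\cU$-linear as well, by equivariance and \eqref{eq:shift}. The map $\phi_0$ is an isomorphism of algebras. Since $\cU\otimes_SF$ surjects onto $\cD_0\otimes_SF$, each $\phi_\mu$ is an isomorphism of bimodules with respect to $\phi_0$.

\emph{Weight zero.} Choose $0\neq s\in S$ such that $\cD_0s$ lies in the image of $\cU$. Let $0\ne D\in\cD_0$. For all $k$ we have $\phi_0(D)^ks=\phi_0(D^ks)\in\cD_0'$, so $c(\phi_0(D))^ks\in S$ by Lemma \ref{lem:content}. Hence $c(\phi_0(D))\in S$, that is, $\phi_0(D)\in\cD_0'$. By symmetry $\phi_0(\cD_0)=\cD'_0$, and so $\phi_0$ preserves contents. Two good filtrations on a finitely generated $\cU$-module differ by a bounded amount, so $\ord\phi_0(D)-\ord D$ is bounded independently of $D$. Replacing $D$ by its powers shows that this difference is zero. We now identify $\cD_0$ with $\cD_0'$.

\emph{Arbitrary weight.} For any nonzero $D_1,D_2\in\cD_\mu$ there are nonzero $u_1,u_2\in\cD_0$ with
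\begin{equation}\label{eq:Ore}
D_1u_1=D_2u_2.
\end{equation}
To see this, multiply $D_1,D_2$ on the left by a nonzero element of $\cD_{-\mu}$ and use the Ore condition in $\cD_0$. Comparing contents in \eqref{eq:Ore} and in its image under $\phi_\mu$, we find that $c(\phi_\mu(D))/c(D)$ is independent of $D$. After multiplying $\phi_\mu$ on the right by an element of $F^\times$, we may therefore assume that it preserves contents. By Lemma \ref{lem:content} it then restricts to an isomorphism of $\cD_0$-bimodules $\cD_\mu\to\cD'_\mu$. Comparing orders in the same way, we see that $\ell(\mu):=\ord\phi_\mu(D)-\ord D$ is independent of $0\neq D\in\cD_\mu$.

\emph{Products.} Embed $\cD'$ in the skew field of fractions of $\cD(U\times A)$. For nonzero $D_1\in\cD_\mu$ and $D_2\in\cD_\nu$, put
\[
t(D_1,D_2):=\phi_\mu(D_1)\,\phi_\nu(D_2)\,\phi_{\mu+\nu}(D_1D_2)^{-1}.
\]
This is a ratio of two elements of the same weight, so it lies in the skew field of fractions of $\cD_0$. For $0\ne u\in\cD_0$ we have
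\[
t(D_1,D_2u)=t(D_1,D_2),\quad t(D_1u,D_2)=t(D_1,uD_2),\quad t(uD_1,D_2)=u\,t(D_1,D_2)\,u^{-1}.
\]
By \eqref{eq:Ore}, the first identity shows that $t(D_1,D_2)$ is independent of $D_2$. The second then shows that it is independent of $D_1$. Call it $t_{\mu,\nu}$. By the third identity it is central, so it lies in $F^\times$ by Lemma \ref{lem:generic}(5). The elements $\phi_\mu(D_1)\phi_\nu(D_2)$ and $\phi_{\mu+\nu}(D_1D_2)$ have the same content, so in fact $t_{\mu,\nu}\in K^\times$. It follows that $\ell$ is additive. By associativity, $t$ is a $2$-cocycle on $L$ with values in $K^\times$.

The products $D_1D_2$ and $D_2D_1$ have the same symbol. As $\phi_{\mu+\nu}$ shifts all orders equally, so do their images. The ring $\gr\cD'$ is a commutative domain, and hence $t_{\mu,\nu}=t_{\nu,\mu}$. A symmetric cocycle defines an extension of abelian groups, which splits because $L$ is free. So after rescaling each $\phi_\mu$ by a constant, $\bigoplus\phi_\mu$ is the desired isomorphism.

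\emph{Uniqueness.} Let $\psi$ be a graded automorphism of $\cD$ fixing the image of $\cU$. It preserves contents, and it fixes $\cD_0$ by Lemma \ref{lem:generic}(2). As above, $\psi(D)D^{-1}$ is independent of $0\ne D\in\cD_\mu$, is central, and lies in $K^\times$. Thus $\psi$ is given by an element of $\Hom(L,K^\times)=A(K)$.

For the last assertion, choose the maps $\cF_{P|Q}$ with $\cF_{P|P}=\mathrm{Id}$, and put $\cF_{Q|Q'}:=\cF_{P|Q'}\circ\cF_{P|Q}^{-1}$.
\end{proof}

For $X=X_P$, this gives the isomorphisms $\cD(X_P)\cong\cD(X_Q)$ announced in the introduction.

\section{Basic properties of $\cD(X)$}\label{sec:basic}

\subsection{The associated graded algebra}

\begin{Prop}\label{prop:gr}
For every admissible $Q$ we have $\gr\cD^Q=K[T^*Y_Q]$. Consequently $\cF_{Q|Q'}$ induces a $G\times A$-equivariant Poisson isomorphism $K[T^*Y_Q]\cong K[T^*Y_{Q'}]$.
\end{Prop}

\begin{proof}
For a $\gr\cU$-module $\cN$, let $\cN^+$ be the module of sections of the associated sheaf over the complement of $\Sigma$. By Lemma \ref{lem:small} and Hartogs' lemma, $(R^Q_\mu)^+=R^Q_\mu$ for all $Q$ and $\mu$. Given $\mu$, choose an admissible $Q'$ for which $\mu$ is dominant. By \eqref{eq:order} and Lemma \ref{lem:coker}, there are isomorphisms of $\gr\cU$-modules $\gr\cD^Q_\mu\cong\gr\cD^{Q'}_\mu=R^{Q'}_\mu$. Hence
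\[
\gr\cD^Q_\mu=(\gr\cD^Q_\mu)^+=(R^Q_\mu)^+=R^Q_\mu,
\]
where the middle equality is again Lemma \ref{lem:coker}. The second assertion follows from the additivity of $\ell_{Q|Q'}$.
\end{proof}

Regard each $\xi\in\Xi$ as a linear form in $S$. For $\mu\in L$ put
\[
p_\mu:=\prod_{\xi\in\Xi}\ \prod_{0\le j<-\xi(\mu)}(\xi-j),
\]
and let $\bar p_\mu$ be its leading form.

\begin{Lem}\label{lem:boundary}
We have $\cD(X)=\bigoplus_\mu\cD^P_\mu p_\mu$ and $K[T^*X^{\sm}]=\bigoplus_\mu R^P_\mu\bar p_\mu$.
\end{Lem}

\begin{proof}
On the affine line with coordinate $x$, put $\xi=x\partial$. The operators of weight $k\ge0$ are $x^kK[\xi]$. Those of weight $-k$ are $\partial^kK[\xi]=x^{-k}\xi(\xi-1)\cdots(\xi-k+1)K[\xi]$. So an element of $\cD(U)\otimes e^\mu S$ is regular on $U\times A_\xi$ if and only if it is divisible by the factor of $p_\mu$ indexed by $\xi$. These factors are pairwise coprime. The first assertion now follows from Lemmas \ref{lem:model} and \ref{lem:content}. The same argument with symbols proves the second.
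\end{proof}

For a chamber $C$, let $\Xi^+$ and $\Xi^-$ be the sets of $\xi\in\Xi$ that are positive and negative on $C$, respectively. Put
\[
p^C_\mu:=\prod_{\xi\in\Xi^+}\ \prod_{0\le j<-\xi(\mu)}(\xi-j)\cdot\prod_{\xi\in\Xi^-}\ \prod_{1\le j\le\xi(\mu)}(\xi+j).
\]
Note that $p^C_\mu=1$ for $\mu\in L_C$.

\begin{Lem}\label{lem:iota}
Let $Q=Q(C)$. There is a $G$-equivariant embedding of graded algebras $\iota_C:\cD(X)\to\cD^Q$ that fixes $S$, has image $\bigoplus_\mu\cD^Q_\mu p^C_\mu$, and shifts orders by an additive function of the weight. In particular, $\iota_C$ is bijective in all weights $\mu\in L_C$.
\end{Lem}

\begin{proof}
Define rational functions $[t]_k$ for $k\in\zz$ by $[t]_0=1$ and $[t]_k=(t+k)[t]_{k-1}$. Then $g_\mu:=\prod_{\xi\in\Xi^-}[\xi]_{\xi(\mu)}$ satisfies $g_{\mu+\nu}=g_\mu^\nu g_\nu$ and $p_\mu g_\mu=p^C_\mu$. For $D$ of weight $\mu$, put $\iota_C(D):=\cF_{P|Q}(D)g_\mu$. This map is multiplicative by \eqref{eq:shift}. The remaining assertions follow from Theorem \ref{thm:Fourier} and Lemma \ref{lem:boundary}.
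\end{proof}

\begin{Thm}\label{thm:gr}
For every normal affine horospherical variety $X$, the symbol map
\[
\gr\cD(X)\longrightarrow K[T^*X^{\sm}]
\]
is an isomorphism, and this algebra is finitely generated. Hence $\cD(X)$ is a finitely generated, left and right Noetherian domain.
\end{Thm}

\begin{proof}
The first assertion follows from Proposition \ref{prop:gr} and Lemma \ref{lem:boundary}. By Lemma \ref{lem:iota}, the subalgebra of $\gr\cD(X)$ with weights in $L_C$ is isomorphic to $\bigoplus_{\mu\in L_C}H^0(Z_Q,\cO(\mu))$, where $Q=Q(C)$. These line bundles are globally generated, the monoid $L_C$ is finitely generated, and $Z_Q$ is projective over an affine variety. So this section ring is finitely generated. Since finitely many monoids $L_C$ cover $L$, the algebra $\gr\cD(X)$ is finitely generated.
\end{proof}

In \cite[Remark 4.18]{Hsu26} it is asked whether $K[T^*X_P^\circ]$ is also the graded ring of a standard filtration by finite-dimensional spaces. The following gives such a filtration if the generators are allowed to have different degrees.

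\begin{Cor}
If $G$ is semisimple, the rings $\cD(X_Q)$ for $Q\in\cP(M)$ have filtrations by finite-dimensional subspaces that are preserved by the Fourier isomorphisms and have graded rings $K[T^*X_Q^\circ]$.
\end{Cor}

\begin{proof}
For $0\ne D\in\cD^P_\mu$, put
\[
\deg D:=\sum_Q\ord\cF_{P|Q}(D)=|\cP(M)|\ord D+\sum_Q\ell_{P|Q}(\mu).
\]
Filter $\cD(X_P)$ by the spans of the homogeneous elements of degree at most $k$, and transport this filtration to each $\cD(X_Q)$. The graded ring is $K[T^*X_P^\circ]$ with a new nonnegative grading. If $\deg D=0$, then $D$ corresponds to a function on every $X_Q$. Its weight is then dominant for both $P$ and the opposite parabolic, so $D$ is constant. Finite generation now shows that each graded piece has finite dimension.
\end{proof}

\subsection{Simplicity}

For $\mu\in L_C$ and $Q=Q(C)$, let $\cV_\mu\subseteq\cD(X)$ be the preimage under $\iota_C$ of the space of functions $H^0(\cB_Q,\cO(\mu))\subseteq\cD^Q_\mu$. Functions have content $1$. So by Lemmas \ref{lem:content} and \ref{lem:generic}(3), an isomorphism $V(\mu)\to\cV_\mu$ is a basis of the $S$-module $\Hom_G(V(\mu),\cD(X)_\mu)$. In particular $\cV_\mu$ does not depend on $C$. For $\mu,\nu\in L_C$, the spaces $\cV_\mu$ and $\cV_\nu$ commute, and $\cV_\mu\cV_\nu=\cV_{\mu+\nu}$.

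Let $\{x_i\}$ and $\{\partial_i\}$ be dual bases of $\cV_\nu$ and $\cV_{-\nu}$. By Lemma \ref{lem:generic}(4),
\[
b_\nu:=\sum_i\partial_ix_i
\]
is a nonzero element of $S$, well defined up to a scalar. We locate its zeros by the Casimir argument of Beilinson and Bernstein \cite{BB}. The inequality used afterwards is the one behind Vogan's weakly fair range \cite{Vo}.

\begin{Lem}\label{lem:Casimir}
Let $\nu\in L_C$. Let $\beta_1,\dots,\beta_k$ be the nonzero highest weights of the $M$-module $V(-\nu)\otimes\nu$, listed with multiplicity. Then $b_\nu(\lambda)$ divides
\begin{equation}\label{eq:bound}
\prod_{j=1}^k(2\lambda+2\rho_P+2\rho_M+\beta_j,\beta_j)\cdot\prod_{\xi\in\Xi^+}\prod_{1\le j\le\xi(\nu)}(\xi(\lambda)+j)\cdot\prod_{\xi\in\Xi^-}\prod_{0\le j<-\xi(\nu)}(\xi(\lambda)-j).
\end{equation}
\end{Lem}

\begin{proof}
Let $Q=Q(C)$, and identify $\cD(X)$ with its image in $\cD^Q$. Let $\{x_i^*\}$ be the basis of $V(-\nu)$ dual to $\{x_i\}$. Consider the embedding of vector bundles on $Y_Q$
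\[
\epsilon:\cL_Q\longrightarrow V(-\nu)\otimes\cL_Q,\qquad\varphi\longmapsto\sum_ix_i^*\otimes x_i\varphi.
\]
On $\cB_Q$, it maps $\cO(\lambda+\tau_Q)$ into $\mathcal E_\lambda:=V(-\nu)\otimes\cO(\lambda+\nu+\tau_Q)$.

The lowest weight space of the $Q$-module $V(-\nu)\otimes\nu$ is a trivial submodule. Extend it to a composition series. This yields a filtration of $\mathcal E_\lambda$ by homogeneous subbundles, whose first term is $\epsilon(\cO(\lambda+\tau_Q))$. The successive quotients are associated with irreducible $M$-modules of highest weights $\lambda+\tau_Q+\beta_j$ for $0\le j\le k$, where $\beta_0:=0$. The Casimir element $\Omega$ of $\fg$ acts on the local sections of the $j$th quotient by the scalar
\[
c_j(\lambda)=|\lambda+\rho_P+\rho_M+\beta_j|^2-|\rho_Q+\rho_M|^2.
\]
Hence $\prod_{j\ge1}(c_j(\lambda)-\Omega)$ maps $\mathcal E_\lambda$ into its first term. On that term it acts by $h(\lambda):=\prod_{j\ge1}(c_j(\lambda)-c_0(\lambda))$, which is the first product in \eqref{eq:bound}.

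These operators depend polynomially on $\lambda$. So they assemble to a $G$-equivariant differential operator $\Pi:V(-\nu)\otimes\cL_Q\to\cL_Q$ with $\Pi\circ\epsilon=h$. Its components $y_i:=\Pi(x_i^*\otimes\cdot)$ lie in $\cD^Q_{-\nu}$ and satisfy $\sum_iy_ix_i=h$. By Lemma \ref{lem:iota}, the $G$-map $x_i^*\mapsto y_ip^C_{-\nu}$ takes values in $\cD(X)$. Therefore $y_ip^C_{-\nu}=\partial_is$ for some $s\in S$ independent of $i$. By \eqref{eq:shift} we get $b_\nu s^\nu=h\cdot(p^C_{-\nu})^\nu$, and the right-hand side is \eqref{eq:bound}.
\end{proof}

\begin{Prop}\label{prop:unit}
Suppose that $X$ is balanced. For any choice of one weight $\nu_C\in L_C$ for each chamber $C$, the polynomials $b_{\nu_C}$ generate the unit ideal of $S$. Consequently
\[
\sum_C\cD(X)\cV_{\nu_C}=\cD(X)=\sum_C\cV_{\nu_C}\cD(X).
\]
\end{Prop}

\begin{proof}
Let $\kappa$ be as in Definition \ref{def:balanced}, and fix a $\qq$-linear projection $r:\overline K\to\qq$. Given $\lambda\in L\otimes\overline K$, choose $C$ with $\gamma:=r(\lambda)+\kappa\in\overline C$. We show that no factor of \eqref{eq:bound}, for $\nu=\nu_C$, vanishes at $\lambda$.

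Each $\beta_j$ is a sum of roots in $\Phi_M^+\cup\Phi_{Q(C)}$. Hence $(\rho_P,\beta_j)=(\kappa,\beta_j)$ and $(\gamma,\beta_j)\ge0$. Moreover $(\rho_M,\beta_j)\ge0$, since $\beta_j$ is a highest weight for $M$. So $r$ sends the factor indexed by $\beta_j$ to
\[
2(\gamma,\beta_j)+2(\rho_M,\beta_j)+|\beta_j|^2>0.
\]
For $\xi\in\Xi^+$ we have $r(\xi(\lambda))\ge-\xi(\kappa)>-1$. For $\xi\in\Xi^-$ we have $r(\xi(\lambda))\le-\xi(\kappa)<0$. So the remaining factors are nonzero as well, and $b_{\nu_C}(\lambda)\ne0$.

The Nullstellensatz gives the first assertion, and with it the first equality. For the second equality, apply the first assertion to the weights $-\nu_C\in L_{-C}$, and note that $b_{-\nu}\in\cV_\nu\cV_{-\nu}$.
\end{proof}

From now on fix $\nu_C\in L\cap C$ for each chamber $C$. Fix also a basis of $\cV_{\nu_C}$ that $\iota_C$ maps to extremal sections, and let $\mathscr B$ be the union of these bases. For $f\in\mathscr B$ belonging to $C$, the map $\iota_C$ embeds $\cD(X)$ in $\cD_f:=\cD(U_f\times A)$.

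Let $D\in\cD_f$ have weight $\mu$. For large $k$, the operators $f^kD$ and $Df^k$ extend to $Y_{Q(C)}$, and their weight $\mu+k\nu_C$ lies in $L_C$. By Lemma \ref{lem:iota}, they belong to $\cD(X)$. Thus $\cD_f$ is the left and right Ore localization $\cD(X)[f^{-1}]$. It is the ring of differential operators on a smooth affine variety of dimension $n$. For a $\cD(X)$-module $\cM$, we write $\cM_f$ for its localization.

\begin{Cor}\label{cor:faithful}
Suppose that $X$ is balanced. For every left or right $\cD(X)$-module $\cM$, the map $\cM\to\bigoplus_{f\in\mathscr B}\cM_f$ is injective.
\end{Cor}

\begin{proof}
An element of the kernel is killed by a power of each $f\in\mathscr B$. As the elements of $\cV_{\nu_C}$ commute, it is killed by $\cV_{k\nu_C}=(\cV_{\nu_C})^k$ for all $C$ and large $k$. Apply Proposition \ref{prop:unit}.
\end{proof}

\begin{Thm}\label{thm:simple}
If $X$ is balanced, then $\cD(X)$ is a simple ring.
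\end{Thm}

\begin{proof}
We argue as in \cite[Proposition 3.1]{LS}. Let $I$ be a nonzero two-sided ideal. Since $\cD(X)$ is a Noetherian domain, $I_f$ is a nonzero two-sided ideal of $\cD_f$ \cite[Proposition 2.1.16]{MR}. The ring $\cD_f$ is simple, so $(\cD(X)/I)_f=0$ for all $f\in\mathscr B$. By Corollary \ref{cor:faithful}, $I=\cD(X)$.
\end{proof}

\subsection{Generators}

For a Borel subgroup, the following theorem is proved in \cite[Proposition 1.1]{LS} with the Euler operators added to the generators.

\begin{Thm}\label{thm:generators}
If $G$ is semisimple, then $\cD(X_P)$ is generated by the commutative subalgebras $\cF_{Q|P}(K[X_Q])$ for $Q\in\cP(M)$.
\end{Thm}

\begin{proof}
Let $\cW$ be the subalgebra they generate. It is graded and $G$-stable, and it contains every $\cV_\mu$. Let $D\in\cD(X_P)$. We first claim that $\cV_{k\nu_C}D\subseteq\cW$ for all $C$ and large $k$.

View $\cW$ in $\cD(X_Q)$, where $Q=Q(C)$. Let $B\subseteq K[\fl+\fn_Q]$ be the restriction of $\gr\cW$ to the cotangent space of $X_Q^\circ$ at the base point. This is a $Q$-stable graded subalgebra. Taking commutators with $K[X_Q]$ shows that it is stable under all derivations with constant coefficients. Let $B_1^\perp\subseteq\fl+\fn_Q$ be the common kernel of the linear forms in $B$. All derivatives of order $d-1$ of a form of degree $d$ in $B$ vanish on $B_1^\perp$. It follows that $B$ is exactly the algebra of polynomials invariant under translation by $B_1^\perp$.

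Let $v\in V(\nu_C)$ be a nonzero vector of weight $\nu_C$. By \eqref{eq:symbol}, the values of the symbols of $\cV_{-\nu_C}$ at $\Ad(u)z$, for $u\in N_Q$, are the coordinates of $a(z)uv$. The map $u\mapsto uv$ is injective because $\nu_C$ is strictly $Q$-dominant. So $B$ separates the points of $z+\fn_Q$ for general $z$, and $B_1^\perp\cap\fn_Q=0$. The space $B_1^\perp$ is $Q$-stable, and $[\fn_Q,z]\ne0$ for $0\ne z\in\fl$ since $G$ is semisimple. Hence $B_1^\perp=0$.

By homogeneity and induction on the order, $\cW$ generates the sheaf $\cD_{X_Q^\circ}$ as a left $\cO$-module. Thus each $f\in\mathscr B$ belonging to $C$ has a power with $f^kD\in\cW$. This proves the claim, and shows that $b_{k\nu_C}D\in\cW$ for all $C$ and large $k$.

It remains to see that the $b_{k\nu_C}$ generate the unit ideal of $S\cap\cW$. By Proposition \ref{prop:unit} and lying over, it suffices to show that $S$ is finite over $S\cap\cW$. For $\nu\ne0$, the spaces $\cV_\nu$ and $\cV_{-\nu}$ cannot both consist of functions on $X_P$. So $b_\nu\in S\cap\cW$ has positive degree by Lemma \ref{lem:generic}(4). It is therefore enough to check that the leading forms of these $b_\nu$ have no common zero $z\ne0$ in $L\otimes\overline K$.

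Choose a $\qq$-linear map $r:\overline K\to\qq$ such that $\nu:=r(z)$ is a nonzero element of $L$. In the notation of Lemma \ref{lem:Casimir}, $\nu-\beta_j$ is a weight of $V(\nu)$. So $|\nu-\beta_j|\le|\nu|$, and $r((z,\beta_j))=(\nu,\beta_j)>0$. Hence the leading form of \eqref{eq:bound} does not vanish at $z$, and neither does that of $b_\nu$.
\end{proof}

\section{$D$-modules}\label{sec:Dmod}

Until \S\ref{ssec:examples} we assume that $X$ is balanced. By Lemma \ref{lem:balanced}, this covers all Braverman-Kazhdan spaces and all $\qq$-Gorenstein $X$. We use freely the standard theory of $D$-modules on the smooth affine varieties $U_f\times A$ \cite{Bj,MR}.

\subsection{Bernstein inequality}

Given Corollary \ref{cor:faithful}, the proof of the next theorem is that of \cite[Lemma 3.2 and Theorem 3.3]{LS}.

\begin{Thm}\label{thm:Bernstein}
For every nonzero finitely generated $\cD(X)$-module $\cM$,
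\[
\GK(\cM)=\max_{f\in\mathscr B}\GK_{\cD_f}(\cM_f).
\]
In particular $\GK(\cM)$ is an integer, and $n\le\GK(\cM)\le2n=\GK(\cD(X))$. The ring $\cD(X)$ is Auslander-Gorenstein and Cohen-Macaulay, of injective dimension $n$.
\end{Thm}

\begin{proof}
We treat left modules. The inequality $\le$ follows from Corollary \ref{cor:faithful}. For the converse, fix $f\in\mathscr B$. Since $\ad f$ is locally nilpotent, there is a finite-dimensional generating subspace $V\subset\cD(X)$ that contains $1,f,f^2$ and is stable under $\ad f$. Say $(\ad f)^qV=0$. The identity
\[
vf^{-k}=\sum_{j=0}^{q-1}\binom{k+j-1}{j}f^{-k-j}(\ad f)^j(v)\qquad(v\in V,\ k\ge1)
\]
gives $f^{-1}Vf^{-k}\subseteq f^{-k-q}V^q$. By induction, $(f^{-1}V)^k\subseteq f^{-kq}V^{kq}$. The space $f^{-1}V$ contains $1$ and generates $\cD_f$. If $\cM_0$ is a finite-dimensional generating subspace of $\cM$, we obtain $\dim(f^{-1}V)^k\cM_0\le\dim V^{kq}\cM_0$, where the left side is computed in $\cM_f$. This proves the formula. The bounds now follow from the smooth case.

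Each $\cD_f$ is Auslander regular and Cohen-Macaulay of global dimension $n$. By flatness,
\[
\Ext^i_{\cD(X)}(\cM,\cD(X))_f\cong\Ext^i_{\cD_f}(\cM_f,\cD_f),
\]
and similarly for right modules. By Corollary \ref{cor:faithful}, the vanishing of these Ext modules can be tested after localization. This gives the Auslander condition, and bounds the injective dimension by $n$. It also shows that the grade of $\cM$ is the least of the grades of the $\cM_f$, which is $2n-\GK(\cM)$. Finally $K[X]$ embeds in the holonomic module $K[U\times A]$ for a big cell $U\subseteq\cB_P$, so it has grade $n$.
\end{proof}

\subsection{Category of $D$-modules}

Take $X=X_P$. For $Q\in\cP(M)$, the isomorphism $\cF_{P|Q}$ defines an exact functor $\mathrm{Loc}_Q(\cM):=\cO_{X_Q^\circ}\otimes_{K[X_Q]}\cM$ from $\cD(X_P)$-modules to quasi-coherent $D$-modules on $X_Q^\circ$. Its right adjoint $\Gamma_Q$ takes global sections. The functors $\mathrm{Loc}_Q\circ\Gamma_{Q'}$ form a comonad on the product of these categories. Its coalgebras form the \textbf{glued category}, in the sense of \cite{BBP}.

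\begin{Thm}
The functor $(\mathrm{Loc}_Q)_{Q\in\cP(M)}$ is an equivalence from the category of $\cD(X_P)$-modules to the glued category.
\end{Thm}

\begin{proof}
As a functor to the product of the categories, it is exact and has a right adjoint. It kills no nonzero module, by Corollary \ref{cor:faithful}. The Barr-Beck theorem therefore applies.
\end{proof}

\subsection{Holonomic modules and Bernstein-Sato polynomials}

Let $X$ again be any balanced variety. A finitely generated $\cD(X)$-module is \textbf{holonomic} if its Gelfand-Kirillov dimension is at most $n$.

\begin{Cor}
Holonomic modules have finite length. For every nonzero $\varphi\in K[X]$, there are $0\ne b(s)\in K[s]$ and $D(s)\in\cD(X)[s]$ with $D(s)\varphi^{s+1}=b(s)\varphi^s$.
\end{Cor}

\begin{proof}
If $\cM$ is holonomic, then so is each $\cM_f$, by Theorem \ref{thm:Bernstein}. By Corollary \ref{cor:faithful}, the length of $\cM$ is at most the sum of the lengths of the $\cM_f$.

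For the second assertion we use Bernstein's argument over the field $K(s)$. Let $U\subseteq\cB_P$ be a big cell. The module $\cD(X_{K(s)})\varphi^s$ is contained in $K(s)[U\times A][\varphi^{-1}]\varphi^s$, which is holonomic on $U\times A$. So it is holonomic, and the chain of submodules $\cD(X_{K(s)})\varphi^{s+k}$ stabilizes at some $k$. Replace $s$ by $s-k$ and clear denominators.
\end{proof}

\subsection{Two examples}\label{ssec:examples}

In both examples $K=\mathbb C$. Let $\mathcal Q\subset\mathbb P^4$ be the quadric $xx'=q(w)$, where $q(w)=w_1^2+w_2^2+w_3^2$. We write $E$ for the Euler operator on a cone.

\begin{Ex}\label{ex:counter}
Let $G=\mathrm{Spin}_5\times\mathrm{SL}_2$, and let $X$ be the affine cone over $\mathcal Q\times\mathbb P^1$ with respect to $\cO(1,4)$. It is a normal horospherical variety of dimension $5$. We construct a nonzero cyclic $\cD(X)$-module $\cM$ with
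\[
(2E+1)\cM=0\qquad\text{and}\qquad\GK(\cM)\le3.
\]
Thus $\cD(X)$ is not simple, and the Bernstein inequality fails. This happens even though $K[X]$ is a simple $\cD(X)$-module \cite[Corollary 1.4]{LS}.

Let $U=\{x\ne0\}\subset\mathcal Q$, an affine $3$-space. The sheaf of algebras $\bigoplus_{t\in\frac12\zz}\cO_Ux^t\boxtimes\cO(4t)$ defines an \'etale double cover of the part of $X^\circ$ lying over $U\times\mathbb P^1$. Differential operators lift to this cover. Hence $\cD(X)$ acts on the odd part of the first cohomology of its structure sheaf, which is
\[
\cN=\bigoplus_{t\in\frac12+\zz}\cN_t,\qquad\cN_t=K[U]x^t\otimes H^1(\mathbb P^1,\cO(4t)).
\]
The operator $E$ acts on $\cN_t$ by $t$, and $\cN_t=0$ for $t>-\frac12$. Let $\omega$ span $H^1(\mathbb P^1,\cO(-2))$. Put $e:=x^{-1/2}\otimes\omega$ and $\cM:=\cD(X)e$.

The Lie algebra $\mathfrak{so}_5$ has two opposite abelian nilradicals $\fn$ and $\fn'$. The first kills $x$ and acts by translations in the coordinates $w/x$ on $U$. The second kills $x'$ and acts by translations in the coordinates $u=w/x'$. Let $\Delta\in U(\fn')$ be the Laplacian in $u$. Since $x=x'q(u)$ and $\Delta(q^t)=2t(2t+1)q^{t-1}$, we have
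\begin{equation}\label{eq:Laplace}
\Delta^j(x^t)=\prod_{i=0}^{j-1}(2t-2i)(2t-2i+1)\cdot(x'/x)^jx^t.
\end{equation}
In particular $\Delta e=0$. The algebra $\fn'$ is abelian and acts locally nilpotently on $\cD(X)$, so $\ad\Delta$ is locally nilpotent. As $\Delta^jDe=(\ad\Delta)^j(D)e$, every element of $\cM$ is killed by a power of $\Delta$.

Suppose that $\cM\cap\cN_t\ne0$. Differentiating along $\fn$ produces a nonzero element $x^t\otimes\omega'\in\cM$. If $t\le-\frac32$, then no power of $\Delta$ kills this element, by \eqref{eq:Laplace}. Since $\cM$ is graded, we conclude that $\cM\subseteq\cN_{-1/2}\cong K[U]$. Therefore $2E+1$ annihilates $\cM$, and so does every operator of nonzero weight. The operators of weight zero act on $\cN_{-1/2}$ through $\cD(U)$. Hence $\GK(\cM)\le\dim U=3$.
\end{Ex}

\begin{Ex}\label{ex:Sp4}
Let $P$ be the Siegel parabolic of $G=\mathrm{Sp}_4\cong\mathrm{Spin}_5$, so that $X_P\subset\mathbb A^5$ is the cone over $\mathcal Q$. We show that the algebra $W_{X_P}$ of \cite{Hsu26} is a proper subalgebra of $\cD(X_P)$, contrary to \cite[Theorem 4.8]{Hsu26}.

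That algebra is generated by $K[X_P]$ and an irreducible $G$-module of operators $\partial_1,\dots,\partial_5$ of degree $-1$. By \cite[Lemma 2.2]{Hsu26}, they satisfy $\partial_1(x^k)=J(k)x^{k-1}$. The nilradical of the dual parabolic is the sum of the standard and determinant representations of $\mathrm{GL}_2$. So the multiset defining $J$ is $\{(0,2),(\frac12,1)\}$, and
\[
J(k)=2k(2k+1)(k+1).
\]

Choose coordinates $y_1,\dots,y_5$ in which the cone is $\sum y_i^2=0$. The classical operators
\[
(2E+3)\frac{\partial}{\partial y_i}-y_i\sum_j\frac{\partial^2}{\partial y_j^2}
\]
preserve the ideal of the cone and span a copy of the same $G$-module. Let $\Theta_i$ be the element of their span corresponding to $\partial_i$, with the common scalar chosen so that $\Theta_1(x^k)=k(2k+1)x^{k-1}$ for $k\in\zz$. By Lemma \ref{lem:generic}(3), $\partial_i=2\Theta_i(E+1)$ for all $i$.

Thus each $\partial_i$ kills the elements of degree $-1$ in $K[X_P][x^{-1}]$. So $W_{X_P}$ preserves the span of the homogeneous elements of degree at least $-1$. On the other hand $\Theta_1(x^{-1})=x^{-2}$, and hence $\Theta_1\notin W_{X_P}$.

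The discrepancy arises in the last step of the proof of \cite[Theorem 4.8]{Hsu26}. Moving an operator of degree $-r$ past a polynomial in $-E$ shifts its argument by $-r$ and not by $r$, so the coprimality used there is lost. In our construction, normalizing by the content is what removes the factor $E+1$.
\end{Ex}

\begin{thebibliography}{KMM87}

\bibitem[BB81]{BB} A.~Beilinson and J.~Bernstein, \emph{Localisation de $\fg$-modules}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{292} (1981), 15--18.

\bibitem[BBP02]{BBP} R.~Bezrukavnikov, A.~Braverman, and L.~Positselskii, \emph{Gluing of abelian categories and differential operators on the basic affine space}, J. Inst. Math. Jussieu \textbf{1} (2002), 543--557.

\bibitem[BGG72]{BGG} I.~N. Bernstein, I.~M. Gelfand, and S.~I. Gelfand, \emph{Differential operators on a cubic cone}, Russian Math. Surveys \textbf{27} (1972), 169--174.

\bibitem[BJ77]{BJ} W.~Borho and J.~C. Jantzen, \emph{\"Uber primitive Ideale in der Einh\"ullenden einer halbeinfachen Lie-Algebra}, Invent. Math. \textbf{39} (1977), 1--53.

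\bibitem[Bj79]{Bj} J.-E. Bj\"ork, \emph{Rings of differential operators}, North-Holland, 1979.

\bibitem[BK02]{BK} A.~Braverman and D.~Kazhdan, \emph{Normalized intertwining operators and nilpotent elements in the Langlands dual group}, Mosc. Math. J. \textbf{2} (2002), 533--553.

\bibitem[BPW16]{BPW} T.~Braden, N.~Proudfoot, and B.~Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}, Ast\'erisque \textbf{384} (2016), 1--73; arXiv:1208.3863.

\bibitem[Br93]{Br} B.~Broer, \emph{Line bundles on the cotangent bundle of the flag variety}, Invent. Math. \textbf{113} (1993), 1--20.

\bibitem[FL25]{FL} B.~Fu and J.~Liu, \emph{The affine closure of cotangent bundles of horospherical spaces}, arXiv:2502.06383.

\bibitem[GR15]{GR} V.~Ginzburg and S.~Riche, \emph{Differential operators on $G/U$ and the affine Grassmannian}, J. Inst. Math. Jussieu \textbf{14} (2015), 493--575.

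\bibitem[GS26]{GS} N.~Grantcharov and A.~Slipper, \emph{Quasi-classical Braverman--Kazhdan intertwiners via quiver varieties}, arXiv:2606.14637.

\bibitem[Hsu21]{Hsu21} C.-H. Hsu, \emph{Asymptotics of Schwartz functions}, arXiv:2112.02403.

\bibitem[Hsu26]{Hsu26} C.-H. Hsu, \emph{Weyl algebras on Braverman-Kazhdan spaces}, arXiv:2606.01206 (June 2026).

\bibitem[Ja03]{Ja} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KMM87]{KMM} Y.~Kawamata, K.~Matsuda, and K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987), 283--360.

\bibitem[LS06]{LS} T.~Levasseur and J.~T. Stafford, \emph{Differential operators and cohomology groups on the basic affine space}, Studies in Lie theory, Progr. Math. \textbf{243}, Birkh\"auser, 2006, 377--403; arXiv:math/0402416.

\bibitem[LSS88]{LSS} T.~Levasseur, S.~P. Smith, and J.~T. Stafford, \emph{The minimal nilpotent orbit, the Joseph ideal, and differential operators}, J. Algebra \textbf{116} (1988), 480--501.

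\bibitem[MR01]{MR} J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian rings}, revised ed., Amer. Math. Soc., 2001.

\bibitem[Mu87]{Mu} I.~M. Musson, \emph{Rings of differential operators on invariant rings of tori}, Trans. Amer. Math. Soc. \textbf{303} (1987), 805--827.

\bibitem[Ri74]{Ri} R.~W. Richardson, \emph{Conjugacy classes in parabolic subgroups of semisimple algebraic groups}, Bull. London Math. Soc. \textbf{6} (1974), 21--24.

\bibitem[Sl26]{Sl} A.~Slipper, \emph{Geometrization of the Schr\"odinger model for the minimal representation of an even orthogonal group: the de Rham setting}, arXiv:2604.11023.

\bibitem[Vo88]{Vo} D.~A. Vogan, \emph{Irreducibility of discrete series representations for semisimple symmetric spaces}, Adv. Stud. Pure Math. \textbf{14} (1988), 191--221.

\bibitem[VP72]{VP} E.~B. Vinberg and V.~L. Popov, \emph{On a class of quasihomogeneous affine varieties}, Math. USSR Izv. \textbf{6} (1972), 743--758.

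\end{thebibliography}

\end{document}
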